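\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\p}{{\mathbf p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Annihilation and separation of kinks]{\bf Annihilation and separation of kinks \\ in the cubic--quintic NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A kink and an antikink of the cubic--quintic NLS equation bound two half-lines of condensate with a vacuum gap between them. We study the fate of such pairs. Every even solution with energy below that of two kinks obeys a global Morawetz estimate and converges locally to the constant state, so that in-phase pairs annihilate. No smallness is assumed, and the energy threshold is sharp. Pairs whose relative phase $\theta$ satisfies $\cos\theta<0$ are asymptotically stable in the energy space, without symmetry, and the width $d$ of their gap tends to infinity. For both signs of $\cos\theta$, the width follows the first-order law $\dot d=-8e^{-d}\cos\theta$ on its natural time scale, although the equation is Hamiltonian. The proofs rest on two exact virial identities.
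\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations}

A focusing and a defocusing nonlinearity acting together make the NLS equation behave like a liquid. This is seen in cubic--quintic optical media \cite{FF} and in quantum droplets of ultracold atoms \cite{PA}. In one dimension, the surface of the liquid is \emph{the kink}, a stationary front between the vacuum and a condensate at zero pressure. Holmer, Kevrekidis, and Pelinovsky \cite{HKP} proved that one kink is orbitally stable, following the physical study \cite{MBKK}.

Much less is known when two such surfaces face each other. Slowly colliding droplets merge in experiments \cite{Ferioli}. Simulations of the quantum droplet model show a kink and an antikink repelling each other while they emit dispersive shock waves \cite{Kats}. Slow bubbles, which are bound states of two kinks, are observed to be unstable \cite{BP}. We know of no rigorous result on the long-time dynamics of two NLS kinks.

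The problem differs from other two-soliton problems because each kink is attached to an infinite mass. A moving kink emits sound, and so it feels friction instead of inertia. For one kink in a weak potential, Kevrekidis and Pelinovsky \cite{KP} proposed a first-order equation of motion and supported it by spectral and numerical results. By contrast, kinks of scalar fields \cite{JKL} and bright NLS solitons \cite{Nguyen} obey Newton's law. First-order laws for two interacting solitary waves are known in equations with built-in dissipation \cite{CP,CMYZ}.

The present work answers two questions: whether attracting kinks destroy each other, and whether repelling kinks survive and separate. The first is a large-data question, since the collision is far from every known solution. In the non-integrable setting, the virial results closest to ours concern small solutions \cite{KMM17}, neighborhoods of one soliton \cite{Ber,Martel}, or time-periodic solutions under conditions on the conserved quantities \cite{AC}.

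\subsection{Main results}

We write the cubic--quintic NLS equation as
\begin{equation}\label{NLS}
i\psi_t+\psi_{xx}=f(|\psi|^2)\psi,\qquad f(\rho)=(1-\rho)(1-3\rho),
\end{equation}
which is the complex conjugate of the equation in \cite{HKP}. It conserves the energy
\[
E(\psi)=\int_\R\left[|\psi_x|^2+|\psi|^2(1-|\psi|^2)^2\right]dx,
\]
and it is globally well-posed in $\mathcal E=\{\psi\in H^1_{\rm loc}(\R):\ \psi_x\in L^2,\ 1-|\psi|^2\in L^2\}$, see Appendix \ref{app}. Unless stated otherwise, solutions take values in $\mathcal E$. The kink is
\[
\phi(x)=(1+e^{-2x})^{-1/2},\qquad \phi'=\phi(1-\phi^2),\qquad E(\phi)=\tfrac12 .
\]
The kink--antikink pair with parameters $\p=(x_+,x_-,\alpha_+,\alpha_-)$ is
\[
\Psi_\p(x)=e^{i\alpha_+}\phi(x-x_+)+e^{i\alpha_-}\phi(x_--x),\qquad d=x_+-x_-,\quad \theta=\alpha_+-\alpha_- .
\]
For a large width $d$, we show in Lemma \ref{lem-energy} that
\begin{equation}\label{pair-energy}
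E(\Psi_\p)=1-4e^{-d}\cos\theta+O(de^{-2d}).
\end{equation}
Thus a wide pair with $\theta=0$, centered at the origin, is even and has energy below $1$. The first theorem covers all such data, and no closeness to a pair is required.

\begin{theorem}\label{th-1}
Let $\psi$ be an even solution of \eqref{NLS} with $E(\psi)<1$. There is $C>0$, depending only on $E(\psi)$, such that
\begin{equation}\label{morawetz}
\int_{-\infty}^{\infty}\int_{-L}^{L}\left[|\psi_x|^2+(1-|\psi|^2)^2\right]dx\,dt\le CL\qquad\text{for all } L\ge1 .
\end{equation}
As $t\to\pm\infty$, we have $|\psi(t,0)|\to1$ and $\psi(t,x)-\psi(t,0)\to0$ locally uniformly in $x$. The threshold is sharp: there is an even solution with $E(\psi)=1$ and $|\psi(t,0)|\le\frac12$ for all $t\ge0$.
\end{theorem}

In particular, the collision leaves no kink, bubble, or breather at its site. The linear growth in $L$ in \eqref{morawetz} is what one obtains for waves that leave at a positive speed.

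No symmetry is assumed in the other two theorems. We measure the distance to a pair by
\[
\N(\psi,\p)^2=\|\partial_x(\psi-\Psi_\p)\|_{L^2(\R)}^2+\|\psi-\Psi_\p\|^2_{L^2(x_-,x_+)}+\big\||\psi|^2-|\Psi_\p|^2\big\|^2_{L^2(\R)} .
\]

\begin{theorem}\label{th-2}
For every $\kappa>0$, there are $\delta_0,C>0$ with the following property. Assume that $\cos\theta_0\le-\kappa$ and $\delta^2:=\N(\psi(0),\p_0)^2+e^{-d_0}\le\delta_0^2$ for some $\p_0$. Then there is $\p\in C^1(\R,\R^4)$ such that
\[
\N(\psi(t),\p(t))^2+e^{-d(t)}\le C\delta^2,\qquad |\theta(t)-\theta_0|\le C\delta,\qquad t\in\R .
\]
As $t\to+\infty$, and likewise as $t\to-\infty$, the width $d(t)$ tends to infinity, the relative phase $\theta(t)$ converges, and both kinks converge:
\[
e^{-i\alpha_\pm(t)}\psi(t,x_\pm(t)\pm y)\to\phi(y)\qquad\text{locally uniformly in } y .
\]
\end{theorem}

The third theorem justifies the law $\dot d=-8e^{-d}\cos\theta$, $\dot\theta=0$.

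\begin{theorem}\label{th-3}
Fix $\theta_0$ with $\cos\theta_0\ne0$. Let $d_0$ be large and let $\|\psi(0)-\Psi_{\p_0}\|_{H^1}\le e^{-d_0}$. There are $C^1$ parameters $\p(t)$ such that $\N(\psi(t),\p(t))=O(e^{-d_0/2})$ and
\begin{equation}\label{law}
d(t)=\log\big(e^{d_0}-8t\cos\theta_0\big)+O(e^{-d_0/6}),\qquad \theta(t)=\theta_0+O(d_0e^{-d_0}),
\end{equation}
uniformly on the following intervals:
\begin{itemize}
\item[(a)] $0\le t\le e^{3d_0/2}$, if $\cos\theta_0<0$;
\item[(b)] $0\le t\le\tau e^{d_0}$ for any fixed $\tau<1/(8\cos\theta_0)$, if $\cos\theta_0>0$.
\end{itemize}
In case {\rm(b)}, there is $D>0$ depending only on $\theta_0$ such that the parameters extend, with $\N^2=O(e^{-d})$, up to a first time $T_*$ at which $d(T_*)=D$. Moreover, $T_*e^{-d_0}\to1/(8\cos\theta_0)$ as $d_0\to\infty$.
\end{theorem}

We state the limits of these results. The convergence is local, and dark solitons may be among the outgoing waves. We do not know whether Theorem \ref{th-1} holds without evenness. The law \eqref{law} is not proved for all times, and the case $\cos\theta_0=0$ is not treated.

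\subsection{Methodology and organization of the paper}

The law \eqref{law} has a simple formal explanation. The overlapping tails exert the pressure $-4e^{-d}\cos\theta$ on each condensate. An outgoing sound wave with this pressure moves each condensate outward with velocity $-4e^{-d}\cos\theta$. The proofs show that the energy carried by this sound does not return.

Section \ref{sec-2} proves \eqref{morawetz}. We use the localized momentum, as in the work of B\'ethuel, Gravejat, and Smets on dark solitons \cite{BGS}, but we write it in the mass coordinate, which is standard for capillary fluids \cite{BDDJ}. With an exponential weight in this coordinate, its derivative is an exact expression that vanishes on the kink and has a sign wherever $|\psi|^2\ge\frac14$. We show that the energy bound $E<1$ is just enough to control the region where $|\psi|^2<\frac14$.

Section \ref{sec-3} proves Theorem \ref{th-2}. The expansion of the energy follows \cite{GS,HKP} and uses the Bogomolny identity \cite{Bog}. Now $\psi$ may vanish in the gap, so the mass coordinate is not available. We replace it by an exact virial identity for the linearized equation. Its weight can be made to decay into the gap, which gives estimates that are uniform in $d$. Factorizing the linearized operators in virial arguments goes back to \cite{KMM22,Martel}, and we borrow inequality \eqref{quartic} from these works. Related virial estimates for dark solitons are in \cite{HM,KM}.

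Section \ref{sec-4} proves Theorem \ref{th-3} by following the incoming acoustic invariant, and it ends with the sharpness assertion of Theorem \ref{th-1}. All identities are derived for smooth solutions. The resulting time-integrated inequalities extend to $\mathcal E$ by the approximation in Appendix \ref{app}. The notation of Section \ref{sec-2} is not used in the later sections.

\section{Proof of the annihilation of kinks}\label{sec-2}

\subsection{Virial identity in the mass coordinate}

The density $\rho=|\psi|^2$ and the current $j=\im(\bar\psi\psi_x)$ satisfy
\begin{equation}\label{conservation}
\rho_t+2j_x=0,\qquad j_t+\partial_x\left(2|\psi_x|^2-\tfrac12\rho_{xx}+P(\rho)\right)=0,\qquad P(\rho)=-2\rho^2(1-\rho).
\end{equation}
Let $\psi$ be even with $E=E(\psi)<1$. The energy density is at least $|(1-\rho)\rho_x|$. Integrating on both sides of a point gives $(1-\rho)^2\le E$, so that $1-\sqrt E\le\rho\le2$. Hence $m=\int_0^x\rho$ is a coordinate on the half-line, and $m_t=-2j$ because $j(t,0)=0$. In the variables $(t,m)$, we set
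\[
\eta=1-\rho,\qquad s=\tfrac12\rho_m,\qquad u=j/\rho .
\]
The equations \eqref{conservation} and the energy become
\begin{equation}\label{lagrange}
(1/\rho)_t=2u_m,\qquad u_t=\tfrac12\big[\rho^2(\rho_{mm}+4\eta)\big]_m,\qquad \int_0^\infty(u^2+s^2+\eta^2)\,dm=\frac E2 ,
\end{equation}
with $s=0$ at $m=0$. The kink corresponds to $u=0$ and $s=\eta=e^{-2m}$.

Fix $\delta\in(0,\frac1{10})$ and a smooth nonincreasing function $\sigma(m)$ such that
\begin{equation}\label{sigma}
\sigma=1\ \text{ on }[0,5],\qquad \sigma\ge-\delta,\qquad |\sigma'|\le\delta,\qquad \sigma(\infty)<0 .
\end{equation}
We define
\[
a(m)=\exp\Big(2\int_0^m\sigma\Big),\qquad \chi(m)=\int_0^ma,\qquad w=s-\sigma\eta,\qquad \eta_0=\eta(t,0).
\]

\begin{lemma}\label{lem-identity}
The functional $I=-\int_0^\infty\chi\,\eta u\rho^{-1}\,dm$ satisfies
\begin{equation}\label{identity}
\dot I=(1-\eta_0)\eta_0^2+\int_0^\infty a\left[u^2+(3-4\eta)w^2+(1-\sigma^2)(1-2\eta)\eta^2+\sigma'\rho\eta^2\right]dm .
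\end{equation}
\end{lemma}

\begin{proof}
It follows from \eqref{lagrange} that
\[
(\eta u/\rho)_t=\big[u^2+\tfrac12\rho\eta(\rho_{mm}+4\eta)+s^2-\eta^2\big]_m .
\]
We integrate by parts twice, using $\chi(0)=0$ and $s|_{m=0}=0$, and obtain
\[
\dot I=\int_0^\infty a\left[u^2+(3-4\eta)s^2+(1-2\eta)\eta^2-2\sigma\rho\eta s\right]dm .
\]
To this we add $(1-\eta_0)\eta_0^2+\int_0^\infty(\sigma a\rho\eta^2)_m\,dm=0$, where
\[
(\sigma a\rho\eta^2)_m=a\left[\sigma'\rho\eta^2+2\sigma^2\rho\eta^2+2\sigma s\eta(3\eta-2)\right].
\]
Completing the square gives \eqref{identity}.
\end{proof}

\subsection{Positivity estimates}

Time is fixed in this subsection, and $C$ denotes absolute constants. We split the main terms of \eqref{identity} as $X_0+X_1-X_2$, where
\begin{gather*}
X_0=(1-\eta_0)\eta_0^2+\int_0^5e^{2m}(3-4\eta)w^2dm,\qquad X_2=\int_5^\infty a(1-\sigma^2)(2\eta-1)_+\eta^2dm,\\
X_1=\int_5^\infty aG\,dm,\qquad G=(3-4\eta)w^2+(1-\sigma^2)(1-2\eta)_+\eta^2 .
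\end{gather*}
We also write $Y=\int_0^\infty a(s^2+\eta^2)dm$ and $\beta(m)=\int_0^m(s-\eta)^2$.

\begin{lemma}\label{lem-center}
We have $X_0\ge\frac14(1-\sqrt E)^2\big(\eta_0^2+\beta(5)\big)$.
\end{lemma}

\begin{proof}
Since $-2s\eta=\eta\eta_m$, the energy in \eqref{lagrange} gives $\beta\le\frac12(1-\eta_0^2)$. On $[0,5]$, we have $(e^{2m}\eta)_m=-2e^{2m}w$. With $y=e^{2m}$, the Cauchy--Schwarz inequality gives $y\eta\le\eta_0+\sqrt{(y^2-1)\beta}$. Therefore
\[
e^{2m}(3-4\eta)\ge3y-4\sqrt{\beta}\sqrt{y^2-1}-4\eta_0\ge\sqrt{9-16\beta}-4\eta_0 .
\]
We integrate this against $d\beta=w^2dm$. The square root is concave in $\beta$, equals $3$ at $\beta=0$, and is at least $\sqrt{1+8\eta_0^2}\ge3\eta_0$ at $\beta=\beta(5)$. Its mean value is thus at least $\frac32(1+\eta_0)$, and
\[
X_0\ge(1-\eta_0)\eta_0^2+\tfrac12(3-5\eta_0)\beta(5).
\]
If $\eta_0\le\frac12$, this is at least $\frac12\eta_0^2+\frac14\beta(5)$. Let $\frac12<\eta_0\le\sqrt E$. The right-hand side is affine in $\beta(5)\in[0,\frac12(1-\eta_0^2)]$, with the endpoint values
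\[
(1-\eta_0)\eta_0^2\qquad\text{and}\qquad\tfrac14(1-\eta_0)^2(3+\eta_0).
\]
Both are at least $\frac14(1-\sqrt E)^2$, and $\eta_0^2+\beta(5)\le1$.
\end{proof}

Away from the origin we use the bounds
\begin{equation}\label{two-sides}
\int_0^m(s^2+\eta^2)\ge\tfrac12\eta(m)^2\tanh2m,\qquad\int_m^\infty(s^2+\eta^2)\ge\tfrac12\eta(m)^2 ,
\end{equation}
which are attained by multiples of $\cosh2m$ and $e^{-2m}$. Together with $E<1$, they imply
\begin{equation}\label{depth}
\eta(m)^2\le\tfrac12(1+e^{-4m}).
\end{equation}
In particular, $3-4\eta\ge0.16$ for $m\ge3$, so that $G\ge0$ on $(5,\infty)$.

\begin{lemma}\label{lem-outer}
We have $X_2\le0.93\,X_1+C\delta Y$ and $Y\le C\big(\eta_0^2+\beta(5)+X_1\big)$.
\end{lemma}

\begin{proof}
For the first bound we may assume that $X_2>0$. Let $b_*$ be the maximum of $a(1-\sigma^2)$ on the compact set $\{m\ge5:\eta\ge\frac12\}$, attained at $m_*$. We claim that
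\begin{equation}\label{two-claims}
X_2\le0.058\,b_*\qquad\text{and}\qquad \tfrac1{16}b_*\le X_1+C\delta Y .
\end{equation}
This suffices, because $16\cdot0.058<0.93$.

Let $J_k$ be the components of $\{\eta>\frac12\}$ that meet $(5,\infty)$. Their lengths $l_k$ are at most $2$, since $\int\eta^2\le\frac12$, so they lie in $(3,\infty)$. We apply \eqref{two-sides} at the two ends of their convex hull and get
\[
\sum_k\int_{J_k}(s^2+\eta^2)\le\tfrac12-\tfrac18(1+\tanh6)<0.251 .
\]
Set $\xi_k=\int_{J_k}(\eta-\frac12)$ and $\xi=\sum\xi_k$. Since $\eta-\frac12$ vanishes at the ends of $J_k$, we have $\xi_k^2\le\frac1{12}l_k^3\int_{J_k}\eta_m^2$. By the inequality of arithmetic and geometric means,
\[
\int_{J_k}(s^2+\eta^2)\ge\frac{3\xi_k^2}{l_k^3}+\frac{l_k}4+\xi_k\ge\sqrt{\tfrac23\xi_k}+\xi_k .
\]
Hence $\sqrt{2\xi/3}+\xi<0.251$, which forces $\xi<0.057$. By \eqref{depth}, $(2\eta-1)\eta^2\le1.001(\eta-\frac12)$ on $J_k$. This proves the first claim in \eqref{two-claims}.

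For the second claim, we define for $0\le\sigma\le1$ and $0\le\eta\le\frac12$
\[
H(\sigma,\eta)=\frac{1-\sigma^2}{4+2\sigma}\,\eta^2\big(3-(4-\sigma)\eta\big),\qquad\text{so that}\quad H(\sigma,\tfrac12)=\frac{1-\sigma^2}{16}.
\]
If $\sigma$ is held fixed, then $-(aH)_m=a[2H_\eta w+2\sigma(\eta H_\eta-H)]$. This is at most $aG$ for every value of $w$, provided that
\[
H_\eta^2\le(3-4\eta)\left[(1-\sigma^2)(1-2\eta)\eta^2-2\sigma(\eta H_\eta-H)\right].
\]
After common factors are removed, the condition reads
\[
9(1+\sigma)\big(2-(4-\sigma)\eta\big)^2\le8(2+\sigma)(3-4\eta)\big(1-(2-\sigma)\eta\big).
\]
It holds because the nonnegative number $2-(4-\sigma)\eta$ is bounded both by $2(1-(2-\sigma)\eta)$ and by $\frac23(3-4\eta)$, while $12(1+\sigma)\le8(2+\sigma)$.

We extend $H$ by $0$ for $\eta<0$, by $H(\sigma,\frac12)$ for $\eta>\frac12$, and by $H(0,\eta)$ for $\sigma<0$. In view of \eqref{sigma}, we then have
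\[
-\big(aH(\sigma,\eta)\big)_m\le aG+C\delta a(s^2+\eta^2)
\]
almost everywhere on $(5,\infty)$. Integration over $(m_*,\infty)$ completes the proof of \eqref{two-claims}.

It remains to bound $Y$. Since $s=w+\sigma\eta$, it is enough to bound $\int a\eta^2$. Let $\sigma(m_1)=\frac12$. The identity $(a\eta^2)_m=-2\sigma a\eta^2-4a\eta w$ gives
\[
\int_0^{m_1}a\eta^2\le2\eta_0^2+16\int_0^{m_1}aw^2 .
\]
Divide $(m_1,\infty)$ into intervals $J$ of length $16$. On each of them, $a$ varies by a bounded factor, $1-\sigma^2\ge\frac34$, and $|\eta|\le\frac14$ on a set of measure at least $8$. Hence $\min_J\eta^2\le C\int_JG$. The equation $\eta_m=-2\sigma\eta-2w$ then gives $\max_J\eta^2\le C\int_JG$. Summation over $J$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th-1}}

By Lemmas \ref{lem-identity}, \ref{lem-center}, and \ref{lem-outer},
\[
\dot I\ge\int_0^\infty au^2dm+X_0+0.07X_1-C\delta Y\ge c\int_0^\infty a(u^2+s^2+\eta^2)\,dm,
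\]
where $\delta$ and $c>0$ are chosen small depending only on $E$. Given a large $L$, we let $\sigma$ decrease from $1$ to $0$ on $[5,5+2/\delta]$, vanish up to $2L$, and decrease to the final value $-1/L$ on $[2L,2L+1]$. Then $a\ge1$ on $[0,2L]$ and $|I|\le C_EL$. The interval $0\le x\le L$ lies in $0\le m\le2L$. Integration in time proves \eqref{morawetz} for large $L$, and hence for all $L\ge1$.

The function $\psi$ is bounded and uniformly continuous on $\R^2$, see Appendix \ref{app}. Suppose that $|1-|\psi(t,0)||+\sup_{|x|\le L}|\psi(t,x)-\psi(t,0)|$ stays away from zero along a sequence $|t_n|\to\infty$. Then it does so on intervals of a fixed length around $t_n$, which contradicts \eqref{morawetz}. The sharpness of the threshold is proved in Section \ref{sec-4-2}.

\section{Proof of the asymptotic stability of kink--antikink pairs}\label{sec-3}

We fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $(-\infty,-1]$ and $\zeta=0$ on $[0,\infty)$. For a large $R$, chosen in Proposition \ref{prop-virial}, we set $\zeta_R(y)=\zeta(y-R-1)$. The constants $C,c$ do not depend on $R$, whereas $C_R,c_R$ may. The symbol $o(1)$ denotes a quantity that tends to zero with $\N+e^{-d}$ for fixed $R$.

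We write $\rho_0=\phi^2$, $\eta_0=1-\phi^2$, and $F(z)=f(|z|^2)z$. The linearized operators at the kink are
\begin{equation}\label{factor}
\begin{aligned}
\mathcal L_-&=-\partial_y^2+V_-=A^*A,& V_-&=1-4\rho_0+3\rho_0^2,& A&=\partial_y-\eta_0,\\
\mathcal L_+&=-\partial_y^2+V_+=B^*B,& V_+&=1-12\rho_0+15\rho_0^2,& B&=\partial_y-(1-3\rho_0),
\end{aligned}
\end{equation}
with $A\phi=0$ and $B\phi'=0$. The orthogonality conditions will be expressed through
\[
\omega(z)=\Big|\int\zeta_R\,\phi\,\re z\,dy\Big|+\Big|\int\phi'\,\im z\,dy\Big| .
\]

\subsection{Expansion of the energy}

Let $\eps=\psi-\Psi_\p$ and $\eps_\pm(y)=e^{-i\alpha_\pm}\eps(x_\pm\pm y)$. The reflection $x\mapsto-x$ exchanges the two kinks, so we give details for the right one. In its frame,
\[
\varphi(y):=e^{-i\alpha_+}\psi(x_++y)=\phi+g+\eps_+,\qquad g(y)=e^{-i\theta}\phi(-y-d).
\]
The interaction term $\mathcal R=F(\phi+g)-F(\phi)-F(g)$ satisfies
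\begin{equation}\label{R}
|\mathcal R|\le C\phi|g|(\phi+|g|)\le Ce^{-d}\big(e^{-|y|}+e^{-|y+d|}\big).
\end{equation}
For small $\N=\N(\psi,\p)$ and $n=|\psi|^2-|\Psi_\p|^2$, we have
\begin{equation}\label{sup}
|\eps(x)|\le C\N\big(1+{\rm dist}(x,[x_-,x_+])\big)^{1/2},\qquad \|n\|_{L^\infty}\le C\N .
\end{equation}
The second bound follows from $\|n\|_{L^\infty}^2\le\|n\|_{L^2}\|n_x\|_{L^2}$ and $\|n_x\|_{L^2}\le C(1+\|\psi\|_{L^\infty})\N$.

\begin{lemma}\label{lem-energy}
If $\N+e^{-d}$ is small and $\omega(\eps_\pm)=0$, then
\begin{equation}\label{energy-bounds}
c_R\N^2-C_Rde^{-2d}\le E(\psi)-1+4e^{-d}\cos\theta\le C\N^2+Cde^{-2d}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Psi_\p=e^{i\alpha_+}\phi_++e^{i\alpha_-}\phi_-$. To the right of the midpoint of the gap, the energy density of $\Psi_\p$ minus those of $\phi_+$ and $\phi_-$ equals
\[
2\cos\theta\,\partial_x(\phi_-\partial_x\phi_+)+O(\phi_+^2\phi_-^2).
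\]
Its integral is $-2e^{-d}\cos\theta+O(de^{-2d})$. The left half gives the same amount, which proves \eqref{pair-energy}. By \eqref{R} and \eqref{sup}, we have $E(\psi)=E(\Psi_\p)+O(e^{-d}\N)+\mathcal Q$, where
\[
\mathcal Q=\int\left[|\eps_x|^2+f(|\Psi_\p|^2)|\eps|^2+(3|\Psi_\p|^2-2)n^2+n^3\right]dx .
\]
The coefficient $f(|\Psi_\p|^2)$ decays exponentially outside the gap. Hence $\mathcal Q\le C\N^2$, and it remains to prove that $\mathcal Q\ge c_R\N^2$.

We first treat one kink. Let $z=u+iv$, $n_0=|\phi+z|^2-\rho_0$, and
\[
\N_0(z)^2=\|z_y\|_{L^2}^2+\|z\|^2_{L^2(-\infty,0)}+\|n_0\|_{L^2}^2 .
\]
We claim that, for small $\N_0$,
\begin{equation}\label{one-kink}
\N_0(z)^2\le C_R\big(E(\phi+z)-\tfrac12+\omega(z)^2\big).
\end{equation}
This is a version of the coercivity estimate in \cite{HKP}. The Bogomolny identity states that $E(\phi+z)-\frac12=\|w\|_{L^2}^2$, where $w=z_y-\eta_0z+n_0(\phi+z)$. On $(-\infty,R+1)$ we have $w=Bu+iAv+O(|z|^2)$. Solving these first-order equations from $y=0$ gives
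\[
z=c_1\phi'+ic_2\phi+\tilde z,\qquad\|\tilde z\|_{H^1(-\infty,R+1)}\le C_R(\|w\|_{L^2}+\N_0^2).
\]
For $y\ge1$, we use the equation
\[
\partial_yn_0=2(1-2\rho_0-n_0)n_0+2\re\big[(\phi+\bar z)w\big],
\]
in which the coefficient of $n_0$ is below $-1$. It gives $\|n_0\|_{L^2(1,\infty)}\le C(\|w\|_{L^2}+|n_0(1)|)$. The definition of $w$ then bounds $z_y$ in $L^2(R,\infty)$, up to the term $\|\eta_0z\|_{L^2(R,\infty)}\le Ce^{-R}\N_0$. Altogether,
\[
\N_0\le C(|c_1|+|c_2|)+C_R(\|w\|_{L^2}+\N_0^2)+Ce^{-R}\N_0 .
\]
Since $\int\zeta_R\phi\phi'$ and $\int\phi\phi'$ are close to $\frac12$, we also have
\[
|c_1|+|c_2|\le C\omega(z)+C_R(\|w\|_{L^2}+\N_0^2)+Ce^{-R}\N_0 .
\]
These two bounds prove \eqref{one-kink} for large $R$.

Now take a partition $\xi_+^2+\xi_-^2=1$ which varies only in the middle third of the gap, with $|\xi_\pm'|\le C/d$. Let $z_\pm$ be $\xi_\pm\eps$, written in the frame of the corresponding kink. In the middle third, the integrand of $\mathcal Q$ is $|\eps_x|^2+(1+o(1))|\eps|^2$. Outside it, replacing $\Psi_\p$ by the nearer kink changes $\mathcal Q$ by $o(1)\N^2$. Therefore
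\[
\mathcal Q=\sum_\pm\big(E(\phi+z_\pm)-\tfrac12\big)+o(1)\N^2,\qquad\sum_\pm\N_0(z_\pm)^2=(1+o(1))\N^2 .
\]
Since $\omega(z_\pm)=o(1)\N$, the bound \eqref{one-kink} gives $\mathcal Q\ge c_R\N^2$.
\end{proof}

\subsection{Decomposition near the family of pairs}

We introduce the local size
\[
\Lambda^2=e^{-2d}+\sum_\pm\int_\R e^{-|y|/2}\big(|\eps_\pm|^2+|\partial_y\eps_\pm|^2\big)dy\le C(\N^2+e^{-2d})
\]
and the overlap $\Gamma(d)=\int\phi'(y)\phi(-y-d)\,dy$, for which $|\Gamma|+|\Gamma'|\le Cde^{-d}$.

\begin{proposition}\label{prop-modulation}
Let $\N(\psi(0),\p_0)+e^{-d_0}$ be small. There is a $C^1$ function $\p(t)$ such that $\omega(\eps_\pm)=0$ and
\[
|\p(0)-\p_0|+\N(\psi(0),\p(0))\le C_R\,\N(\psi(0),\p_0).
\]
It exists as long as $\N+e^{-d}$ remains small. It satisfies $|\dot\p|\le C_R\Lambda$ and
\begin{gather}
|\dot x_\pm|\le C\|A\im\eps_\pm\|_{L^2(R,R+1)}+Ce^{-d}+o(1)\Lambda,\label{mod-x}\\
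|\dot\alpha_\pm-4e^{-d}\cos\theta|\le C_R(\Lambda^2+de^{-d}\Lambda),\label{mod-alpha}\\
\Big|\frac{d}{dt}\big(\theta-2\Gamma(d)\sin\theta\big)\Big|\le C_R\Lambda^2 .\label{mod-theta}
\end{gather}
\end{proposition}

\begin{proof}
Up to $o(1)$, the Jacobian of the four orthogonality conditions is diagonal, with entries $\pm\int\zeta_R\phi\phi'$ and $-\frac12$. The implicit function theorem gives $\p(t)$. It is of class $C^1$ because the test functions are smooth and decay exponentially. With $\eps_+=u+iv$, equation \eqref{NLS} becomes
\begin{equation}\label{eq-eps}
\partial_t\eps_+=\mathcal L_-v-i\mathcal L_+u+\dot x_+(\phi'+\partial_y\eps_+)-i\dot\alpha_+(\phi+\eps_+)+\dot x_-g_y-i\dot\alpha_-g-i\mathcal R-i\mathcal S,
\end{equation}
where $\mathcal S=F(\phi+g+\eps_+)-F(\phi+g)-F'(\phi)\eps_+$. We have $|\mathcal S|\le C(\phi+|g|)|g||\eps_+|+C|\eps_+|^2$, and hence $\int e^{-|y|}|\mathcal S|\le C\Lambda^2$.

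We pair the real part of \eqref{eq-eps} with $\zeta_R\phi$ and the imaginary part with $\phi'$, and we do the same for the left kink. This gives $|\dot\p|\le C_R\Lambda$. It also gives \eqref{mod-x}, because $\int\zeta_R\phi\,\mathcal L_-v=\int\zeta_R'\phi\,Av$ and $\int\phi|\mathcal R|\le Ce^{-d}$. Since $\mathcal L_+\phi'=0$, the imaginary parts yield
\begin{equation}\label{phases}
\tfrac12\dot\alpha_\pm+\dot\alpha_\mp\Gamma\cos\theta+\dot x_\mp\Gamma'\sin\theta=\mathcal F+O_R(\Lambda^2),\qquad\mathcal F=-\int\phi'\re\mathcal R\,dy .
\end{equation}
The force $\mathcal F$ is the same for both kinks, because it is even in $\theta$. Subtracting the two equations gives \eqref{mod-theta}. Finally, $\re\mathcal R=(V_+-1)\re g+O(\phi|g|^2)$ and $(V_+-1)\phi'=\phi'''-\phi'$. Thus
\[
\mathcal F=-e^{-d}\cos\theta\int\big[(\phi''+\phi')e^{-y}\big]'dy+O(de^{-2d})=2e^{-d}\cos\theta+O(de^{-2d}),
\]
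and \eqref{mod-alpha} follows from \eqref{phases}.
\end{proof}

\subsection{Linear virial estimate}

For $z=u+iv$, we put $p=Bu$ and $q=Av$. For weights $\chi$ and $h$, we consider the functional $\int(2\chi uq+huv)\,dy$. Its derivative along the linearized flow $u_t=A^*q$, $v_t=-B^*p$ is
\begin{equation}\label{Q}
Q_{\chi,h}(z)=\int\left[(\chi'-2\chi\eta_0+h)q^2+(3\chi'+2\chi\eta_0-h)p^2+(2k'-h')up+h'qv\right]dy,
\end{equation}
where $k=\chi'+(2-4\rho_0)\chi$. To check this, write $u=\phi'y_1$, so that $p=\phi'y_1'$ and $BA^*(\chi u)=-\phi'(\chi y_1'+ky_1)'$. Integration by parts then gives
\begin{align*}
2\int\chi qA^*q&=\int(\chi'-2\chi\eta_0)q^2,\\
-2\int p\,BA^*(\chi u)&=\int\left[(3\chi'+2\chi\eta_0)p^2+2k'up\right],
\end{align*}
and the derivative of $\int huv$ is $\int[h(q^2-p^2)+h'(qv-up)]$.

The choice $\chi=1/\eta_0=1+e^{2y}$ and $h=2$ gives $k=2$ and the exact identity
\begin{equation}\label{exact}
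Q_{1+e^{2y},\,2}(z)=2\int e^{2y}(q^2+3p^2)\,dy .
\end{equation}
We modify these weights at both ends. For $\gamma\in(0,\frac14)$, let
\[
\chi_0(y)=c_\gamma\int_{-\infty}^y\gamma e^{\gamma y'}\zeta(y')\,dy',
\]
where $c_\gamma=1+O(\gamma)$ is such that $\chi_0=1$ for $y\ge0$. We set
\[
a(y)=\begin{cases}2e^{2y},&y\le R,\\ 2e^{2R}e^{-(y-R)/2},&y\ge R,\end{cases}\qquad \chi=\chi_0+\int_{-\infty}^ya,\qquad h=(2\chi\eta_0+\chi_0')\zeta_R .
\]
The function $h$ and its derivative are bounded uniformly in $R$. We define
\[
\mathcal X^2=\int_\R a(p^2+q^2)\,dy,\qquad \mathcal K^2=\int_{-\infty}^0\big|\partial_y(e^{\gamma y/2}z)\big|^2dy,\qquad \D(z)^2=\mathcal X^2+\mathcal K^2+|z(0)|^2 .
\]

\begin{lemma}\label{lem-linear}
There is $\gamma>0$ such that the following holds for all large $R$. If $z\in H^1_{\rm loc}$ vanishes near $-\infty$ and $u,u_y,q\in L^2(0,\infty)$, then
\begin{gather}
Q_{\chi,h}(z)\ge c\,\D(z)^2-C\omega(z)^2,\label{coercive}\\
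\int_\R e^{-|y|/2}\big(|z|^2+|z_y|^2\big)dy+\int_0^\infty a\big(u^2+u_y^2+q^2\big)dy\le C\D(z)^2 .\label{controls}
\end{gather}
\end{lemma}

\begin{proof}
Until $\gamma$ is chosen, the constants are independent of $\gamma$ as well as of $R$. We write $z=c_1\phi'+ic_2\phi+\tilde u+i\tilde v$, where
\[
\tilde u(y)=\phi'(y)\int_0^y\frac p{\phi'},\qquad\tilde v(y)=\phi(y)\int_0^y\frac q\phi ,
\]
so that $|c_1|+|c_2|$ is comparable to $|z(0)|$. For $y\ge0$ we have $\phi'=\phi^3e^{-2y}$, $a'\le2a$, and $a\ge e^{-y/2}$. The inequalities of Young and Cauchy--Schwarz give
\begin{equation}\label{right}
\int_0^\infty\big(a\tilde u^2+e^{-y/2}\tilde v^2\big)dy+\sup_{[0,R+1]}\tilde v^2\le C\mathcal X^2 .
\end{equation}
For $y\le0$, we have $|z(y)|\le e^{\gamma|y|/2}(|z(0)|+|y|^{1/2}\mathcal K)$. These bounds prove \eqref{controls}.

Let $L\ge1$. On $[-L,0]$ we have $|\tilde u|+|\tilde v|\le C_L\mathcal X$. We split the two integrals in $\omega(z)$ at $y=-L$ and obtain
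\[
|z(0)|\le C\omega(z)+C_L\mathcal X+Ce^{-L/2}(|z(0)|+\mathcal K).
\]
For large $L$, it follows that
\begin{equation}\label{M}
M:=|z(0)|^2+\|z\|^2_{H^1(-1,0)}+\int_{-\infty}^0e^y|z|^2dy\le C\omega(z)^2+C_L\mathcal X^2+Ce^{-L/2}\mathcal K^2 .
\end{equation}

Let $Q^0$ be the form obtained by replacing $\chi_0$ with $1$. By \eqref{exact}, its integrand for $y<R$ is $a(q^2+3p^2)$. For $y>R$ we have $\chi\eta_0\le Ce^{-2R}a$ and $2k'=-5a+O(e^{-2R}a)$. The integrand there is
\[
a(q^2+3p^2-5up)+O(e^{-2R})\,a(q^2+p^2+u^2)+O(1)\,|qv|\,\mathbf 1_{[R,R+1]} .
\]
By \eqref{right}, the last two terms contribute $O(e^{-R})(\mathcal X^2+M)$. Up to an error of the same size, the relation $p=u_y+2u-3\eta_0u$ gives $\int_R^\infty aup=\frac94\int_R^\infty au^2-\frac12a(R)u(R)^2$. Hence, up to this error,
\[
\int_R^\infty a(3p^2-5up)=\int_R^\infty a(3p^2-9up+9u^2)-2a(R)u(R)^2\ge\frac34\int_R^\infty ap^2-2a(R)u(R)^2 .
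\]
To control the boundary term, we note that
\[
a(R)\tilde u(R)^2\le\int_0^Rap^2\cdot\int_0^R\frac{e^{-2(R-y)}}{\phi(y)^6}\,dy ,
\]
and that the last integral tends to $\frac12$ as $R\to\infty$. Thus $a(R)u(R)^2\le\frac34\int_0^Rap^2+Ce^{-2R}M$. We conclude that $Q^0\ge\frac12\mathcal X^2-Ce^{-R}M$ for large $R$.

The difference $Q_{\chi,h}-Q^0$ is the derivative of $\int(\chi_0-1)\im(\bar zz_y)$ along the linearized flow. It equals
\[
\int_{-\infty}^0\left[2\chi_0'|z_y|^2-\tfrac12\chi_0'''|z|^2+(1-\chi_0)(V_+'u^2+V_-'v^2)\right]dy .
\]
On $(-\infty,-1)$, the first two terms integrate to $2c_\gamma\gamma\int|\partial_y(e^{\gamma y/2}z)|^2$ plus $O(\gamma^2)|z(-1)|^2$. Moreover, $|1-\chi_0|\le C\gamma(1+|y|)$ and $|V_\pm'|\le Ce^{2y}$. Therefore
\[
Q_{\chi,h}\ge\tfrac12\mathcal X^2+\gamma\mathcal K^2-C(\gamma+e^{-R})M .
\]
We insert \eqref{M} and choose first $L$ large, then $\gamma$ small, and then $R\ge\log(1/\gamma)$. This proves \eqref{coercive}.
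\end{proof}

From now on, $\gamma$ is fixed.

\subsection{Nonlinear virial estimate}

\begin{proposition}\label{prop-virial}
For every $\kappa>0$, one can choose $R$ so that the following holds. On every time interval on which $\N+e^{-d}$ is small enough and $|\cos\theta|\ge\kappa$, there is a function $J(t)$ such that
\begin{equation}\label{virial}
|J|\le C_R(\N^2+e^{-2d}),\qquad J(t_2)-J(t_1)\ge c_R\int_{t_1}^{t_2}\Lambda^2dt\quad\text{for } t_1\le t_2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to one forced kink.} In the frame of the right kink, we set
\[
z=u+iv=\zeta(-y-d-1)\big(\eps_++(1-\zeta(y))g\big).
\]
Then $z=0$ for $y\le-d-1$, $z=\eps_+$ for $-d\le y\le-1$, and $z=\varphi-\phi$ for $y\ge0$. By \eqref{sup}, $z$ is $o(1)$ in $H^1(-\infty,R+1)$. Equation \eqref{eq-eps} gives
\begin{equation}\label{eq-z}
z_t=\mathcal L_-v-i\mathcal L_+u+\dot x_+(\phi'+z_y)-i\dot\alpha_+(\phi+z)-i\mathcal S_0+\mathcal G,
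\end{equation}
where $\mathcal S_0=F(\phi+z)-F(\phi)-F'(\phi)z$. The source $\mathcal G$ vanishes for $y\ge0$. It consists of $\mathcal R$, the terms $\dot x_-g_y$ and $\dot\alpha_-g$, terms of size $|g||\eps_+|$, and commutators with the two cutoffs. Hence
\begin{equation}\label{G}
|\mathcal G|\le Ce^{-d}e^{-|y|}+C_Re^{-|y+d|}\big(\Lambda+|\eps_+|+|\partial_y\eps_+|\big).
\end{equation}

The phase of $\varphi$ may drift far to the right, so we use polar variables there. For $y\ge1$, we write
\[
\varphi=re^{i\vartheta},\qquad n=r^2-\rho_0,\qquad U=r-\phi,\qquad V=\phi\vartheta,
\]
with $\vartheta(1)$ small. Then $AV=\phi\vartheta_y$ and $\|n\|_{L^\infty}=o(1)$. We put $\xi(y)=\zeta(y-2)$ and define
\[
Z=\xi z+(1-\xi)(U+iV),\qquad\D_+=\D(Z),\qquad\Sigma=\D_++\D_-+e^{-d},
\]
where $\D_-$ is the same quantity for the left kink. For $y\ge1$, we have $|z-Z|\le C|Z|^2$, $|z|\le C|Z|$, and $|z_y|\le C(|Z_y|+|Z|)$. On $[1,R+1]$, the change of variables is smooth and tangent to the identity. Using \eqref{controls} and $\omega(\eps_+)=0$, we obtain
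\begin{equation}\label{compare}
\Lambda\le C_R\Sigma,\qquad\|Z-z\|_{H^1(-\infty,R+1)}=o(1)\Sigma,\qquad\omega(Z)\le Ce^{-d}+o(1)\Sigma .
\end{equation}
Since $a\ge e^{2R}$ on $[R,R+1]$, the bounds \eqref{mod-x} and \eqref{mod-alpha} become
\begin{equation}\label{rates}
|\dot x_+|\le Ce^{-R}\D_++Ce^{-d}+o(1)\Sigma,\qquad\dot\alpha_+=4e^{-d}\cos\theta+o(1)\Sigma .
\end{equation}
The virial functional of the right kink is $I_+=I_1+I_2$, where
\[
I_1=\int(2\xi\chi\,uAv+huv)\,dy,\qquad I_2=\int\chi_2\,n\,\vartheta_y\,dy,\qquad\chi_2=(1-\xi)\chi .
\]
It satisfies $|I_+|\le C_R(\N^2+e^{-2d})$.

\emph{Step 2. The inner functional.} By \eqref{eq-z},
\begin{multline*}
\dot I_1=Q_{\xi\chi,h}(z)+\dot x_+\int(2\xi\chi\phi'Av+h\phi'v)-\dot\alpha_+\int h\phi u\\
+I_1'(z)\big[\dot x_+z_y-i\dot\alpha_+z-i\mathcal S_0+\mathcal G\big].
\end{multline*}
To estimate the last line, we integrate by parts and write
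\[
I_1=\int\xi\chi_0\im(\bar zz_y)+\int(b_1uv_y+b_2uv),
\]
where $b_1,b_2$ vanish for $y\ge R+1$ and are bounded by $C_Re^{-2|y|}$ together with their derivatives. We also have $\mathcal S_0=F(z)-z+O(\phi|z|^2)$. By \eqref{controls}, the contributions of $\dot x_+z_y$, $\dot\alpha_+z$, and $\mathcal S_0$ are $o(1)\Sigma^2$ whenever they carry one of the weights $b_1,b_2,\phi$. The first integral in $I_1$ is gauge invariant, so only two terms are left:
\[
-\dot x_+\int(\xi\chi_0)'\im(\bar zz_y)\qquad\text{and}\qquad\int(\xi\chi_0)'P(|z|^2),
\]
with $P$ as in \eqref{conservation}. Their parts over $y\ge0$ are $o(1)\Sigma^2$. For $y\le0$, set $\tilde z=e^{\gamma y/2}z$. The first term is bounded by $C|\dot x_+|\,\|z\|_{L^2(-\infty,0)}\mathcal K=o(1)\Sigma^2$. For the second term, integration by parts in $\int e^{-\gamma y}|\tilde z|^4$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{quartic}
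\int_{-\infty}^0e^{\gamma y}|z|^4dy\le16\gamma^{-2}\|z\|^2_{L^\infty(-\infty,0)}\mathcal K^2=o(1)\Sigma^2 .
\end{equation}
Finally, \eqref{G} gives
\[
|I_1'(z)[\mathcal G]|\le C\int_{-\infty}^0e^{\gamma y}|\mathcal G|(|z|+|z_y|)\,dy\le Ce^{-d}\D_++C_Re^{-\gamma d}\Lambda^2 .
\]

\emph{Step 3. The outer functional.} For $y\ge1$, we have
\[
n_t=\dot x_+(r^2)_y-2(r^2\vartheta_y)_y,\qquad\vartheta_t=\dot x_+\vartheta_y-\dot\alpha_+-\vartheta_y^2-\mu,\qquad\mu=f(r^2)-r_{yy}/r .
\]
It follows that
\[
\dot I_2=\dot x_+\int(\chi_2\rho_0'-\chi_2'n)\vartheta_y+\int\big[\chi_2'(r^2+n)-\chi_2\rho_0'\big]\vartheta_y^2+\int(\chi_2n)_y\,\mu .
\]
Let $W=r^2(1-r^2)^2$ and $b=\chi_2'n-\chi_2\rho_0'$. Since $(r^2)_y\mu=(W-r_y^2)_y$, the last integral equals
\[
\int\left[\chi_2'(r_y^2-W)+bf(r^2)+r_y\,\partial_y(b/r)\right]dy .
\]
This integrand is a quadratic polynomial in $r_y$. Its coefficients are smooth in $r$ and are bounded by $Ca$, together with their $r$-derivatives. The original form $\int(\chi_2n)_y\mu$ shows that the integral vanishes to second order at $r=\phi$, with the quadratic part $-2\int A^*(\chi_2U)\mathcal L_+U$. Its Taylor remainder is therefore at most $C\|U\|_{L^\infty}\int a(U^2+U_y^2)$. We conclude that
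\[
\dot I_2=Q_{\chi_2,0}(U+iV)+\dot x_+\int\chi_2\rho_0'\vartheta_y+o(1)\Sigma^2 .
\]

\emph{Step 4. Coercivity.} The form \eqref{Q} is linear in $(\chi,h)$. By \eqref{compare}, the two forms found in Steps 2 and 3 add up to $Q_{\chi,h}(Z)+o(1)\Sigma^2$. The integrals $\int_0^\infty\chi^2\phi'^2/a$ and $\int_0^{R+1}1/a$ are bounded uniformly in $R$. Thus, by \eqref{controls}, the linear expressions that multiply $\dot x_+$ and $\dot\alpha_+$ are bounded by $C\D_++o(1)\Sigma$. Lemma \ref{lem-linear}, \eqref{compare}, and \eqref{rates} now give
\[
\dot I_+\ge c\D_+^2-Ce^{-2d}-C(e^{-R}\D_++e^{-d})\D_+-o(1)\Sigma^2 .
\]
We add the same bound for the left kink. For large $R$,
\begin{equation}\label{sum}
\dot I_++\dot I_-\ge c_1(\D_+^2+\D_-^2)-C_1e^{-2d}-o(1)\Sigma^2,
\end{equation}
where $c_1$ and $C_1$ do not depend on $R$.

\emph{Step 5. Control of the interaction.} The force rotates the phase of the condensate, and this can be detected at the distance $R$. Let $v_R=-\int\zeta_R'\,v\,dy$. By \eqref{eq-z} and \eqref{controls},
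\[
\dot v_R=\dot\alpha_+\int\zeta_R'\phi+\int u\,\mathcal L_+\zeta_R'+o(1)\Sigma=\dot\alpha_+\int\zeta_R'\phi+O(e^{-R}\D_+)+o(1)\Sigma ,
\]
where $\int\zeta_R'\phi$ is close to $-1$. We also have $v_R=o(1)$ and $|\dot d|\le C_R\Sigma$. In view of \eqref{rates}, the function $I_0=-{\rm sgn}(\cos\theta)\,e^{-d}v_R$ satisfies
\[
\dot I_0\ge3\kappa e^{-2d}-Ce^{-R}e^{-d}\D_+-o(1)\Sigma^2 .
\]
We set $J=I_++I_-+C_1\kappa^{-1}I_0$. We choose $R$ so large that the cross term is absorbed by \eqref{sum}, and then we take $\N+e^{-d}$ small. This gives $\dot J\ge c\Sigma^2\ge c_R\Lambda^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th-2}}

We fix $R$ by Proposition \ref{prop-virial} with $\kappa/2$ in place of $\kappa$. From here on, constants may depend on $\kappa$. On any interval $[0,T]$ on which that proposition applies, \eqref{virial} and \eqref{mod-theta} give
\begin{equation}\label{integrated}
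\int_0^T\Lambda^2dt\le C\sup_{[0,T]}(\N^2+e^{-2d}),\qquad|\theta(T)-\theta(0)|\le C\sup_{[0,T]}(\N^2+de^{-d}).
\end{equation}
Consider the maximal interval on which $\N+e^{-d}$ is below the required small constant and $\cos\theta<-\kappa/2$. Lemma \ref{lem-energy} at $t=0$ gives $E(\psi)-1\le C\delta^2$. Since $\cos\theta$ is negative, the same lemma gives $\N^2+e^{-d}\le C\delta^2$ on the whole interval. By \eqref{integrated}, $|\theta-\theta_0|\le C\delta$ there. For small $\delta_0$, the interval is therefore $[0,\infty)$, and
\[
\int_0^\infty\Lambda^2dt\le C\delta^2 .
\]
The function $e^{-d}$ is Lipschitz and square integrable, so $d\to\infty$. Then \eqref{mod-theta} shows that $\theta$ converges. The functions $\eps_\pm$ are uniformly continuous in $(t,y)$, so the integrability of $\Lambda^2$ implies that $\eps_\pm\to0$ locally uniformly. Negative times follow from the symmetry $\psi(t)\mapsto\bar\psi(-t)$.

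\section{Justification of the friction law}\label{sec-4}

\subsection{Proof of Theorem \ref{th-3}}

We fix $R$ by Proposition \ref{prop-virial} with $\kappa=\frac12|\cos\theta_0|$. Initially, $\N+|\p(0)-\p_0|\le Ce^{-d_0}$. In case (a), Theorem \ref{th-2} gives
\begin{equation}\label{apriori}
\N^2+e^{-d}\le Ce^{-d_0}
\end{equation}
for all times. In case (b), Lemma \ref{lem-energy} at $t=0$ gives $1-E(\psi)\ge ce^{-d_0}$. As long as the decomposition exists, the same lemma gives
\begin{equation}\label{attract}
\N^2\le Ce^{-d},\qquad e^{-d}\ge ce^{-d_0}.
\end{equation}
If $D$ is large, then \eqref{integrated} and \eqref{attract} show that the decomposition exists, with $\cos\theta\ge\kappa$, until the first time $T_*\le\infty$ at which $d=D$. To prove \eqref{law} in case (b), we assume that $d\ge d_0-K$, where $e^{-K}<1-8\tau\cos\theta_0$. This gives \eqref{apriori}. The assumption is then removed by continuity, since \eqref{law} improves it.

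Let $[0,T]$ be an interval on which \eqref{apriori} holds, with $T\le e^{3d_0/2}$. By \eqref{integrated}, we have $\int_0^T\Lambda^2\le Ce^{-d_0}$, and the bound on $\theta$ in \eqref{law} follows. We also get $\int_0^T\Lambda\le Ce^{d_0/4}$, so that $d\le Ce^{d_0/4}$. Integration of \eqref{mod-alpha} yields
\begin{equation}\label{phase-sum}
(\alpha_++\alpha_-)\Big|_0^T=8\cos\theta_0\int_0^Te^{-d}dt+O(d_0e^{-3d_0/4}).
\end{equation}
We claim that the absence of incoming sound leads to
\begin{equation}\label{acoustic}
(d+\alpha_++\alpha_-)\Big|_0^T=O(e^{-d_0/6}).
\end{equation}

To prove this, let $\lambda=e^{2d_0/3}$ and
\[
\Xi(t,x)=\zeta\Big(\frac{x-x_+(T)-2(T-t)}\lambda-2\Big)\,\zeta\Big(\frac{x_-(T)-2(T-t)-x}\lambda-2\Big).
\]
The two edges of this cutoff have width $\lambda$ and move inward at the sound speed $2$. Since $|\dot x_\pm|\le1$, they stay at a distance at least $\lambda$ from the gap. On each side we write $\psi=re^{i\Theta}$, where $\Theta=\alpha_\pm+\vartheta$ as in Section \ref{sec-3}. We consider
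\[
\mathcal M(t)=\int\Xi\,(1-|\psi|^2)\,dx+\int|\Xi_x|\,\Theta\,dx .
\]
On the right edge, put $\nu=-\Xi_x$. We use \eqref{conservation}, the equation $\Theta_t=-\Theta_x^2-f(r^2)+r_{xx}/r$, and the expansion $f(r^2)=2(r^2-1)+3(r^2-1)^2$. The linear terms of first order cancel, and the right edge contributes to $\dot{\mathcal M}$ the amount
\[
\int\left\{\nu\left[2(r^2-1)\Theta_x-\Theta_x^2-3(r^2-1)^2+r_x^2/r^2\right]+\nu_{xx}\log r\right\}dx .
\]
The left edge contributes its mirror image. By \eqref{apriori}, the energy on the edges is $O(e^{-d_0})$. Hence
\[
|\dot{\mathcal M}|\le C\big(\lambda^{-1}e^{-d_0}+\lambda^{-5/2}e^{-d_0/2}\big),\qquad|\mathcal M(T)-\mathcal M(0)|\le Ce^{-d_0/6}.
\]
Since $\phi^2=\frac12(1+\tanh x)$, we have $\int(1-|\Psi_\p|^2)=d+O(de^{-d})$. At $t=T$, the cutoff is supported in an interval of length $O(\lambda)$, so that
\[
\mathcal M(T)=(d+\alpha_++\alpha_-)(T)+O(\lambda^{1/2}e^{-d_0/2}).
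\]
At $t=0$, the $H^1$ bound on the data gives the same formula with the error $O((T+\lambda)^{1/2}e^{-d_0})$. Both errors are $O(e^{-d_0/6})$, which proves \eqref{acoustic}.

The estimates \eqref{phase-sum} and \eqref{acoustic} hold for every admissible $T$. They show that
\[
d(t)=d_0-8\cos\theta_0\int_0^te^{-d}\,dt'+b(t),\qquad|b|\le Ce^{-d_0/6}.
\]
Differentiating $e^{d-b}$, we find $e^{d(t)-b(t)}=e^{d_0}-8\cos\theta_0\int_0^te^{-b}\,dt'$. This proves \eqref{law}.

It remains to determine $T_*$ in case (b). Let $S(t)=\int_0^te^{-2d}\,dt'$. By \eqref{virial} and \eqref{attract},
\[
cS(t)\le J(t)-J(0)\le Ce^{-d(t)}+Ce^{-2d_0}\le Ce^{-d(t)}\qquad\text{for } t<T_* .
\]
Thus $\dot S\ge cS^2$, with $c$ independent of $\tau$ and $d_0$. It follows that $T_*-t_1\le C/S(t_1)$ for every $t_1\in(0,T_*)$. We take $t_1=\tau e^{d_0}$. By \eqref{law}, $e^{d_0}S(t_1)\to\tau/(1-8\tau\cos\theta_0)$ as $d_0\to\infty$. Therefore
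\[
\tau\le\liminf T_*e^{-d_0}\le\limsup T_*e^{-d_0}\le\tau+C\,\frac{1-8\tau\cos\theta_0}\tau .
\]
Letting $\tau\to1/(8\cos\theta_0)$ completes the proof.

\subsection{Sharpness of the threshold in Theorem \ref{th-1}}\label{sec-4-2}

Let $\psi_n$ be the even solution with initial data $\phi(x-n)+\phi(-x-n)$. By \eqref{pair-energy}, $E(\psi_n)<1$ for large $n$. By the part of Theorem \ref{th-1} already proved, there is a first time $T_n>0$ at which $|\psi_n(T_n,0)|=\frac12$. Theorem \ref{th-3} and $|\dot x_\pm|\le1$ show that $T_n\to\infty$.

By Appendix \ref{app}, a subsequence of $\bar\psi_n(T_n-t,x)$ converges locally uniformly on $\R^2$ to an even weak solution $\psi$. It satisfies $E(\psi(0))\le1$, and $\psi-\psi(0)\in L^\infty_{\rm loc}(\R,H^1)$. By equicontinuity, the mass of $\psi_n(T_n)$ on $[0,1]$ is bounded below. Hence \eqref{depth} bounds $|\psi(0,x)|$ from below for $|x|\ge1$, and $\psi(0)\in\mathcal E$. By uniqueness, $\psi$ is the solution of \eqref{NLS} with these data. It satisfies $|\psi(t,0)|\le\frac12$ for all $t\ge0$, so the convergence in Theorem \ref{th-1} fails. Therefore $E(\psi)=1$.

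\appendix

\section{Well-posedness and approximation in $\mathcal E$}\label{app}

We recall the standard facts used above, see \cite{Gallo} and \cite[Appendix A]{HKP}. Let $\psi_0\in\mathcal E$. The function $(e^{it\partial_x^2}-1)\psi_0$ belongs to $C(\R,H^1)$, and its $H^1$ norm is at most $C(1+|t|^{1/2})\|\partial_x\psi_0\|_{L^2}$. The map $w\mapsto F(\psi_0+w)$ is locally Lipschitz on $H^1$. The contraction principle gives a local solution in $\psi_0+C_tH^1$, which is unique in $\psi_0+L^\infty_tH^1$. It depends continuously on $H^1$ perturbations of $\psi_0$, preserves evenness and higher regularity, and conserves the energy.

The energy bounds $\|\psi\|_{L^\infty}$, $\|\psi_x\|_{L^2}$, and $\|F(\psi)\|_{H^1}$. Hence the solution is global, and $\|\psi(t+t')-\psi(t)\|_{H^1}$ is bounded in terms of $E$ and $|t'|$. Duhamel's formula also gives $\|\psi(t+t')-\psi(t)\|_{L^2}\le C|t'|^{1/2}$ for $|t'|\le1$. Thus $\psi$ is uniformly H\"older continuous on $\R^2$, with constants that depend only on $E$.

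Mollifying $\psi_0$ with an even kernel produces smooth solutions whose difference from $\psi$ tends to zero in $C([-T,T],H^1)$ for every $T$. The energy, the modulation parameters, and the functionals $\N$, $\Lambda$, $J$, and $\mathcal M$ converge along this approximation. This extends \eqref{morawetz}, \eqref{virial}, and \eqref{acoustic} to all solutions in $\mathcal E$.

\end{document}
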